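\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newcommand\NN{\mathbb{N}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\WW{\mathcal{W}}
\newcommand\QQ{\mathcal{Q}}
\newcommand\BB{\mathcal{B}}
\newcommand\EE{\mathcal{E}}
\newcommand\GG{\mathcal{G}}
\newcommand\KK{\mathcal{K}}
\newcommand\PP{\mathcal{P}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator\dist{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title{Level sets of Weierstrass functions\\ at the critical exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
This paper determines the dimension of the level sets of the nowhere differentiable functions
\begin{equation*}
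\sum_{n=0}^\infty b^{-n}\cos(2\pi b^n x) \qquad\mbox{and}\qquad \sum_{n=0}^\infty b^{-n}\sin(2\pi b^n x),
\end{equation*}
where $b\geq 2$ is an integer. Many of these sets are uncountable, and for the analogous function of Takagi their Hausdorff dimension can be as large as $1/2$. We prove that for the trigonometric series every level set, and more generally the intersection of the graph with any line, has Hausdorff, box and Assouad dimension zero. The result allows arbitrary phases, and it holds for $\sum b^{-n}\phi(b^n x)$ with any real analytic periodic $\phi$, unless the sum is itself analytic. As a consequence, these functions preserve the Hausdorff dimension of every set, and they can agree with a differentiable function only on a set of dimension zero.

\bigskip
{\it AMS 2020 subject classification}: 26A27, 28A78 (primary), 28A80, 42A55 (secondary)

\bigskip
{\it Key words and phrases}: Weierstrass function, Cell\'erier function, Zygmund class, Level set, Hausdorff dimension, Occupation measure, Inverse theorem
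\end{abstract}

\section{Introduction}

For an integer $b\geq 2$, the Weierstrass cosine and sine series with critical exponent are
\begin{equation*}
W(x)=\sum_{n=0}^\infty \frac{\cos(2\pi b^n x)}{b^n}, \qquad S(x)=\sum_{n=0}^\infty \frac{\sin(2\pi b^n x)}{b^n}.
\end{equation*}
For large even $b$, the second series is Cell\'erier's example \cite{Cellerier} of a continuous function without a derivative, and Hardy \cite{Hardy} proved for all $b$ that neither series has a finite derivative anywhere. Both are close relatives of Takagi's function $T(x)=\sum 2^{-n}\dist(2^n x,\ZZ)$, whose level sets are well understood. Almost every level set of $T$ is finite \cite{Buc08}, but the top one has Hausdorff dimension $1/2$ \cite{Baba}. De Amo et al.~\cite{ABDF} showed that no level set of $T$ has larger dimension, and Allaart \cite{Allaart} found the sharp bounds when signs are inserted in the series.

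For the trigonometric series, only the first part of this picture has been available. Buczolich \cite{Buc08,Buc10} proved for $b=2$ that the occupation measure of $S$ is singular and that almost every level set of $S$ is finite; see also his recent survey \cite{Buc26}. There are many exceptional levels, however. By a theorem of Garg \cite{Garg} on nowhere monotone functions, the level sets of $W$ and $S$ are uncountable for a residual set of levels in the range. The question of how large these sets can be appears to have remained open.

More is known when the amplitudes $b^{-n}$ are replaced by $\lambda^n$ with $1/b<\lambda<1$. Ren and Shen \cite{RS} found the Hausdorff dimension of the graph for all analytic generators, and Buczolich, K\"aenm\"aki and Maga \cite{BKM} studied the level sets for prevalent generators. In that range the slices of the graph are tied to its Assouad dimension: for the Takagi family, the largest dimension of a slice is the Assouad dimension minus one \cite{ABK,SY}, and Selmi and Yu \cite{SY} give a related description for Weierstrass functions. This connection is lost at $\lambda=1/b$. The graph of $T$ has Assouad dimension one \cite{Jiang}, in spite of its level sets of dimension $1/2$.

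We answer the question for the following class of functions. Write $e(x):=e^{2\pi ix}$, and let $\WW_b$ consist of all sums
\begin{equation}
f(x)=\sum_{n=0}^\infty b^{-n}\phi_n(b^n x), \qquad \phi_n(x)=\sum_{k\in\ZZ\setminus b\ZZ}\hat\phi_n(k)e(kx),
\label{eq:class}
\end{equation}
in which the $\phi_n$ are real valued and, for some constants $A,a>0$,
\begin{equation}
|\hat\phi_n(k)|\leq Ae^{-a|k|}\quad\mbox{for all $n,k$}, \qquad \liminf_{n\to\infty}\,\max_k|\hat\phi_n(k)|>0.
\label{eq:conditions}
\end{equation}
This class contains every series $\sum c_n b^{-n}\cos(2\pi b^n x+\theta_n)$ with arbitrary phases $\theta_n$ and with real $c_n$ bounded away from zero and infinity in absolute value. In particular, it contains $W$ and $S$. We write $\dim_H$ for Hausdorff dimension and $|I|$ for the length of an interval $I$.

\subsection{A uniform bound for all lines}

Our main result holds with one constant for all levels, slopes, locations and scales.

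\begin{theorem} \label{thm:main}
Let $f\in\WW_b$ and $\eps>0$. There is a constant $C$ such that for all $s,y\in\RR$, all intervals $I$ and all $\delta$ with $0<\delta\leq|I|\leq 1$, the set
\begin{equation*}
\{x\in I: |f(x)-sx-y|\leq\delta\}
\end{equation*}
can be covered by at most $C(|I|/\delta)^\eps$ intervals of length $\delta$. In particular, each of the sets $\{x\in[0,1]: f(x)=sx+y\}$ has Hausdorff, box and Assouad dimension zero.
\end{theorem}

For series with a single generator, this leads to a dichotomy.

\begin{corollary} \label{cor:dichotomy}
Let $\phi:\RR\to\RR$ be real analytic with period $1$, and put $W_\phi(x):=\sum_{n=0}^\infty b^{-n}\phi(b^n x)$. Either $W_\phi$ is real analytic, or it differs by a constant from a member of $\WW_b$. In the second case every level set of $W_\phi$ in $[0,1]$ has dimension zero, in each of the above senses.
\end{corollary}

Analyticity of $\phi$ cannot be weakened to smoothness. Take a nonzero $C^\infty$ function $\phi\geq 0$ supported, modulo $1$, in $(0,b^{-N})$. Then $W_\phi$ is not identically zero, but it vanishes at each $x$ whose base $b$ expansion has no $N$ consecutive zeros. The dimension of this set tends to $1$ as $N\to\infty$.

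Theorem \ref{thm:main} and Corollary \ref{cor:dichotomy} are proved in Section \ref{sec:main}. We count the cells of a grid that the graph meets in each horizontal row, and follow these counts from one scale to the next. This technique is taken from \cite{ABDF,Allaart}, where the pieces of the graph in a row fall into a few types according to their slope, and the counts are bounded by products of small matrices. Here the pieces are curved and have many different shapes. We show that in a crowded row, most pieces belong to clusters of nearly identical ones, and that after magnification the members of a cluster become vertical translates of each other by well spread amounts. Their contributions to the finer rows therefore cannot pile up.

To measure this effect we use $\ell^q$ norms and the inverse theorem of Shmerkin \cite{Shmerkin}, which is the one deep result that the proof quotes. The plan of contradicting an extremal $\ell^q$ growth rate is also his, and Lemma \ref{lem:smoothing} is an analogue of \cite[Theorem 5.1]{Shmerkin}. Magnification was used to turn a nonlinear superposition into a convolution, in the setting of entropy, by B\'ar\'any, Hochman and Rapaport \cite{BHR} and by Ren and Shen \cite{RS}. Lemma \ref{lem:separation} is a form of the transversality property in \cite{RS}; we give a direct proof for our class.

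\subsection{Images and differentiable restrictions}

The uniformity in Theorem \ref{thm:main} has consequences beyond single level sets. The {\em occupation measure} $\mu_f$ is the image under $f$ of Lebesgue measure on $[0,1]$.

\begin{theorem} \label{thm:images}
Let $f\in\WW_b$.
\begin{enumerate}[(i)]
\item For every set $E\subset\RR$, $\dim_H f(E)=\dim_H E$.
\item For each $\eps>0$ there is a constant $C$ such that $\mu_f(J)\leq C|J|^{1-\eps}$ for all intervals $J$ with $0<|J|\leq 1$.
\end{enumerate}
\end{theorem}

Thus the singular measure in Buczolich's theorem has a distribution function that is H\"older continuous of every order less than one. Both parts of the theorem are false for $T$.

\begin{theorem} \label{thm:restrictions}
Let $f\in\WW_b$ and $E\subset\RR$. If the restriction of $f$ to $E$ has a finite derivative at every nonisolated point of $E$, then $\dim_H E=0$. In particular, $\dim_H\{x: f(x)=g(x)\}=0$ whenever $g$ is differentiable or convex.
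\end{theorem}

For Lipschitz $g$ the situation is the opposite. The members of $\WW_b$ lie in the Zygmund class, so by a theorem of Makarov (see \cite{DLN}) their difference quotients are bounded at each point of a set of dimension one. Hence they agree with Lipschitz functions on sets of dimension arbitrarily close to one.

Theorems \ref{thm:images} and \ref{thm:restrictions} are proved in Section \ref{sec:consequences}. Section \ref{sec:open} records some questions that our method does not answer.

\section{Preliminaries} \label{sec:prelim}

Fix $f\in\WW_b$ and a real number $q>1$. The letters $C$ and $c$ denote positive constants which may change from line to line. They may depend on $f$, $q$ and other fixed parameters, but never on the slope $s$, the location or the scale. By \eqref{eq:conditions}, the derivatives of $\phi_n$ of any given order are bounded uniformly in $n$.

For $s\in\RR$, let $\Gamma_s$ be the graph of $x\mapsto f(x)-sx$ over $\RR$. By a {\em square} we mean a set
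\begin{equation*}
Q=[x_0,x_0+r)\times[y_0,y_0+r), \qquad 0<r\leq 1,
\end{equation*}
and we call $[x_0,x_0+r)$ its {\em base}. Given $M\in\NN$, cut $Q$ into $M^2$ congruent squares, and let $Q[M]$ be the collection of those which meet $\Gamma_s$. The dependence on $s$ is suppressed. Number the rows $0,\dots,M-1$ from the bottom, and let $N_{Q,M}(k)$ be the number of members of $Q[M]$ in row $k$. For all other $k\in\ZZ$, put $N_{Q,M}(k):=0$.

For a finite collection $\QQ$ of squares from one grid, let $\QQ[M]:=\bigcup_{Q\in\QQ}Q[M]$ and
\begin{equation*}
\|\QQ\|_q:=\Big(\sum_{\rm rows}\big(\mbox{number of members of $\QQ$ in the row}\big)^q\Big)^{1/q}.
\end{equation*}
Then $\QQ[M][M']=\QQ[MM']$ and $\|\QQ\cup\QQ'\|_q\leq\|\QQ\|_q+\|\QQ'\|_q$. Define
\begin{equation*}
\Lambda(M):=\sup_{s,Q}\|Q[M]\|_q, \qquad \tau:=\limsup_{M\to\infty}\frac{\log\Lambda(M)}{\log M}.
\end{equation*}
Clearly $1\leq\Lambda(M)\leq M^2$, so for each $\eps>0$ there is a constant $C_\eps$ such that
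\begin{equation}
\Lambda(M)\leq C_\eps M^{\tau+\eps}, \qquad M\in\NN.
\label{eq:growth}
\end{equation}

\begin{lemma} \label{lem:refine}
For all $\QQ$ and $M$, $\|\QQ[M]\|_q\leq\Lambda(M)\|\QQ\|_q$.
\end{lemma}

\begin{proof}
A row containing $n$ members of $\QQ$ splits into $M$ rows. The vector of counts in these rows is a sum of $n$ vectors $N_{Q,M}$, so its $\ell^q$ norm is at most $n\Lambda(M)$. Now take $q$th powers and sum over the rows of $\QQ$.
\end{proof}

\begin{lemma} \label{lem:slope}
Let $Q$ be a square of side $r$, let $M\geq 2$, and put
\begin{equation*}
G(x):=\sum_{n:\,b^n<M/r}b^{-n}\phi_n(b^n x)-sx.
\end{equation*}
At least one of the following holds:
\begin{enumerate}[(a)]
\item each row contains at most $C$ members of $Q[M]$;
\item $|G'|\leq C\log M$ on the base of $Q$.
\end{enumerate}
In both cases, $\#Q[M]\leq CM\log M$. In particular, $\tau\leq 1$.
\end{lemma}

\begin{proof}
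Note that $|f(x)-sx-G(x)|\leq Cr/M$. Suppose $|G'|\geq 1$ on the whole base. If two points of $\Gamma_s\cap Q$ lie in the same row, their abscissas satisfy $|x-x'|\leq|G(x)-G(x')|\leq Cr/M$. This gives (a), and hence $\#Q[M]\leq CM$.

Otherwise $|G'|<1$ somewhere on the base. The term $\phi_n'(b^n x)$ of $G'$ varies over the base by at most $C\min\{b^n r,1\}$, and the sum of these bounds over $b^n<M/r$ is at most $C\log M$. This gives (b). Then $f(x)-sx$ varies by at most $C(r/M)\log M$ over each column, so each column contains at most $C\log M$ members of $Q[M]$.
\end{proof}

We need the following part of Shmerkin's inverse theorem, written here for the group $\ZZ/H\ZZ=\{0,\dots,H-1\}$. A {\em dyadic block} of length $2^j$ is a set of the form $\ZZ\cap[i2^j,(i+1)2^j)$ with $i\in\ZZ$.

\begin{theorem}[{\cite[Theorem 2.1]{Shmerkin}}] \label{thm:inverse}
Given $q>1$, $\eps>0$ and $D_0\in\NN$, there are an integer $D\geq D_0$ and a number $\eps'>0$ such that the following holds for all sufficiently large $\ell\in\NN$. Let $H=2^{\ell D}$, and let $\mu$ and $\nu$ be probability vectors on $\ZZ/H\ZZ$ with
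\begin{equation*}
\|\mu*\nu\|_q\geq H^{-\eps'}\|\mu\|_q.
\end{equation*}
Then, after a translation of $\mu$, there are a subset $X$ of its support and positive integers $r_0,\dots,r_{\ell-1}$ such that:
\begin{enumerate}[(i)]
\item $\|\mu 1_X\|_q\geq H^{-\eps}\|\mu\|_q$, and $\mu(k)\leq 2\mu(k')$ for all $k,k'\in X$;
\item each dyadic block of length $H2^{-jD}$ that meets $X$ contains exactly $r_j$ dyadic blocks of length $H2^{-(j+1)D}$ that meet $X$;
\item the set $J:=\{j: r_j\geq 2^{(1-\eps)D}\}$ satisfies $2^{D\#J}\geq H^{-\eps}\|\nu\|_q^{-q/(q-1)}$.
\end{enumerate}
\end{theorem}

\section{The uniform bound} \label{sec:main}

A graph that met exactly one square in each row would have $\|Q[M]\|_q=M^{1/q}$. We show that the true growth rate is no larger.

\begin{proposition} \label{prop:rate}
For each $q>1$, $\tau\leq 1/q$.
\end{proposition}

Subsection \ref{subsec:separation} compares different pieces of the graph. In Subsections \ref{subsec:smoothing} and \ref{subsec:clusters} we assume that the proposition fails and derive two estimates, which are combined into a contradiction in Subsection \ref{subsec:conclusion}.

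\subsection{Separation of the pieces} \label{subsec:separation}

Call a square $P$ {\em $b$-adic of level $p$} if its base is $[wb^{-p},(w+1)b^{-p})$, where $p\geq 0$ and $w=w(P)$ are integers. Let $y_0$ be the height of its lower edge. The dilation and translation that carry $P$ onto $[0,1)^2$ take $\Gamma_s$ to the graph of $g_P+F_p$, where
\begin{align*}
g_P(u)&:=\sum_{i=1}^p b^i\phi_{p-i}\Big(\frac{w+u}{b^i}\Big)-s(w+u)-b^p y_0,\\
F_p(u)&:=\sum_{i=0}^\infty b^{-i}\phi_{p+i}(b^i u).
\end{align*}
We refer to these as the {\em coordinates of $P$}. The rough part $F_p$ satisfies $|F_p|\leq C$ and, since $b$ is an integer, it is the same for all squares of level $p$. The smooth part satisfies
\begin{equation}
g_P''(u)=\sum_{i=1}^p b^{-i}\phi_{p-i}''\Big(\frac{w+u}{b^i}\Big).
\label{eq:second-derivative}
\end{equation}
Write $\|h\|_{C^d}:=\max_{0\leq l\leq d}\max_{[0,1]}|h^{(l)}|$.

\begin{lemma} \label{lem:separation}
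There are integers $d\geq 2$ and $t\geq 1$, depending only on $f$, with the following property. Let $P$ and $P'$ be $b$-adic squares of level $p$ such that $w=w(P)$ and $w'=w(P')$ satisfy $0<|w-w'|<b^{p-t}$. Put $h:=g_P-g_{P'}$. Then:
\begin{enumerate}[(i)]
\item $\|h\|_{C^d}\geq c|w-w'|^{-d}$;
\item for $0<\delta\leq 1$, the set $\{u\in[0,1]: |h(u)|\leq\delta^d\|h\|_{C^d}\}$ can be covered by at most $C$ intervals of length $\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:conditions}, there are positive integers $n_0$ and $t_0$ such that
\begin{equation}
\max_{|k|<2^{t_0}}|\hat\phi_n(k)|\geq c \qquad\mbox{for all $n\geq n_0$}.
\label{eq:large-coefficient}
\end{equation}
Put $t:=t_0+n_0$. Write $w-w'=b^v\Delta$ with $b\nmid\Delta$, so that $v<p-t$. When we subtract the expressions \eqref{eq:second-derivative} for $P$ and $P'$, the terms with $i\leq v$ cancel. Hence
\begin{equation}
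h''(u)=b^{-v}\Psi\Big(\frac{w'+u}{b^v}\Big),
\label{eq:h-and-Psi}
\end{equation}
where
\begin{equation*}
\Psi(x):=\sum_{i=1}^{p-v}b^{-i}\left[\phi_{p-v-i}''\Big(\frac{x+\Delta}{b^i}\Big)-\phi_{p-v-i}''\Big(\frac{x}{b^i}\Big)\right].
\end{equation*}
Expanding in Fourier series gives
\begin{equation}
\Psi(x)=\sum_{i\geq 1}\ \sum_{k\in\ZZ\setminus b\ZZ}\alpha_{i,k}\,e(kx/b^i),
\label{eq:Psi-series}
\end{equation}
with $\alpha_{i,k}=-4\pi^2k^2b^{-i}\hat\phi_{p-v-i}(k)\big(e(k\Delta/b^i)-1\big)$ for $i\leq p-v$, and $\alpha_{i,k}=0$ otherwise. The frequencies $k/b^i$ in \eqref{eq:Psi-series} are distinct, because $b\nmid k$.

Some prime divides $b$ to a higher power than it divides $\Delta$. If $b^{t_0}$ divides $k\Delta$, then this prime divides $k$ at least $t_0$ times, so $|k|\geq 2^{t_0}$. Thus $|e(k\Delta/b^{t_0})-1|\geq 4b^{-t_0}$ for $0<|k|<2^{t_0}$. Since $p-v-t_0\geq n_0$, it follows from \eqref{eq:conditions} and \eqref{eq:large-coefficient} that
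\begin{equation}
|\alpha_{i,k}|\leq C_1b^{-i}k^2e^{-a|k|}\quad\mbox{for all $i,k$}, \qquad \max_{|k|<2^{t_0}}|\alpha_{t_0,k}|\geq c_1,
\label{eq:family}
\end{equation}
where $C_1,c_1>0$ depend only on $f$.

Let $\KK$ be the family of all series \eqref{eq:Psi-series} that satisfy \eqref{eq:family}. Its members are analytic in the strip $|\operatorname{Im}x|<a/4\pi$, and $\KK$ is compact under uniform convergence in this strip. No member vanishes identically, since $\alpha_{i,k}$ is the mean value of $\Psi(x)e(-kx/b^i)$ over $\RR$. By compactness, there are $d\geq 2$ and $c>0$ such that $\max_{l\leq d-2}|\Psi^{(l)}(0)|\geq c$ for all $\Psi\in\KK$; otherwise some member would have all its derivatives zero at $0$. As $\KK$ is translation invariant, the same bound holds at every real point. Also $|\Psi^{(d-1)}|\leq C$ on $\RR$. By \eqref{eq:h-and-Psi}, for every $u\in[0,1]$,
\begin{equation*}
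\max_{l\leq d}|h^{(l)}(u)|\geq cb^{-v(d-1)}, \qquad |h^{(d+1)}(u)|\leq Cb^{-vd}.
\end{equation*}
The first inequality proves (i), because $b^v\leq|w-w'|$. Together with Taylor's formula at $u$, the two inequalities also give
\begin{equation*}
\|h\|_{C^{d+1}}\leq C\max_{l\leq d}|h^{(l)}(u)|, \qquad u\in[0,1].
\end{equation*}

Consequently $[0,1]$ splits into at most $C$ intervals, on each of which there is an $l\in\{0,\dots,d\}$ with $|h^{(l)}|\geq c\|h\|_{C^d}$ throughout. Let $Z$ be the part of the set in (ii) that lies in one such interval. If $l=0$, then $Z$ is empty unless $\delta^d\geq c$, and in that case (ii) is trivial. Suppose $l\geq 1$, and suppose $Z$ contains $l+1$ points with mutual distances at least $B\delta$, where $B\geq 1$. The mean value theorem for divided differences gives a point $\xi$ of the interval with
\begin{equation*}
|h^{(l)}(\xi)|\leq (l+1)!\,\frac{\delta^d\|h\|_{C^d}}{(B\delta)^l}\leq\frac{(d+1)!}{B}\|h\|_{C^d}.
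\end{equation*}
This is impossible for a large enough constant $B$. So $Z$ is covered by at most $d$ intervals of length $2B\delta$, which proves (ii).
\end{proof}

\subsection{Smoothing by convolution} \label{subsec:smoothing}

From here until the end of the proof of Proposition \ref{prop:rate}, assume that
\begin{equation}
\gamma:=\tau-1/q>0.
\label{eq:assumption}
\end{equation}
By Lemma \ref{lem:slope}, $\gamma<1$. We first show that averaging a vector of row counts over well spread translations brings its norm below the extremal rate.

\begin{lemma} \label{lem:smoothing}
For each $\beta\in(0,1)$ there is $\eta_0>0$ such that the following holds for all sufficiently large $M$. If $\nu$ is a probability vector on $\ZZ\cap[-M,M]$ with $\max\nu\leq M^{-\beta}$, then for all $s$ and all squares $Q$,
\begin{equation*}
\|\nu*N_{Q,M}\|_q\leq M^{\tau-\eta_0}.
\end{equation*}
\end{lemma}

\begin{proof}
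Put $\eps:=\gamma\beta/8$. By the definition of $\tau$ and Lemma \ref{lem:slope}, there is $D_0\geq 2$ such that for all $D\geq D_0$ and all squares $P$,
\begin{equation}
\Lambda(2^D)\leq 2^{(\tau+\eps)D}, \qquad \#P[2^D]\leq 2^{(1+\eps)D}.
\label{eq:block-bounds}
\end{equation}
Take $D$ and $\eps'$ from Theorem \ref{thm:inverse}, and let $H=2^{\ell D}$ be the least power of $2^D$ with $H\geq 4M$. Write $N:=N_{Q,M}$, which we may assume is not zero. Reduction modulo $H$ is injective on $\ZZ\cap[-M,2M)$, so it preserves the norms of $N$, $\nu$ and $\nu*N$.

If $\|\nu*N\|_q<H^{-\eps'}\|N\|_q$, then $\|\nu*N\|_q\leq M^{\tau-\eps'/2}$ for large $M$, by \eqref{eq:growth}. Otherwise Theorem \ref{thm:inverse} applies to $\mu=N/\|N\|_1$ and $\nu$. Undoing the translation, we regard the resulting set $X$ as a set of rows of $Q[M]$. By part (ii) of that theorem, $\#X=\prod_j r_j$.

For $j=2,\dots,\ell$, group the cells of the grid containing $Q[M]$ into squares with $H2^{-jD}$ cells on a side, called squares of generation $j$. Do this so that the generations are nested and their rows correspond to the translated dyadic blocks. Since $H2^{-2D}\leq M$, these squares are no larger than $Q$. Call one of them {\em active} if it contains a member of $Q[M]$ whose row belongs to $X$. There are at most $C=C(D)$ active squares of generation $2$. If $P$ is active of generation $j<\ell$, then its active children belong to $P[2^D]$ and lie in at most $r_j$ rows. By H\"older's inequality and \eqref{eq:block-bounds}, their number is at most
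\begin{equation*}
\Theta_j:=\min\big\{r_j^{1-1/q}\,2^{(\tau+\eps)D},\ 2^{(1+\eps)D}\big\}.
\end{equation*}
Define $\Theta_0,\Theta_1\geq 1$ by the same formula. Counting the active squares of generation $\ell$ gives $\sum_{k\in X}N(k)\leq C\prod_{j<\ell}\Theta_j$. Hence, by Theorem \ref{thm:inverse}(i),
\begin{equation*}
\|N\|_q\leq H^\eps\|N1_X\|_q\leq 2H^\eps(\#X)^{1/q-1}\sum_{k\in X}N(k)\leq CH^\eps\prod_{j=0}^{\ell-1}\Theta_j r_j^{1/q-1}.
\end{equation*}
Each factor of the last product is at most $2^{(\tau+\eps)D}$. For $j\in J$, the second term in the definition of $\Theta_j$ gives the better bound $2^{(1/q+2\eps)D}=2^{(\tau-\gamma+2\eps)D}$. Moreover $\|\nu\|_q^{q/(q-1)}\leq\max\nu$, so Theorem \ref{thm:inverse}(iii) yields $2^{D\#J}\geq H^{-\eps}M^\beta$. Since $H\leq CM$, we conclude that
\begin{equation*}
\|\nu*N\|_q\leq\|N\|_q\leq CH^{\tau+3\eps}\,2^{-\gamma D\#J}\leq CM^{\tau+4\eps-\gamma\beta}=CM^{\tau-\gamma\beta/2}.
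\end{equation*}
The lemma follows with $\eta_0:=\min\{\eps'/2,\gamma\beta/3\}$.
\end{proof}

\subsection{Clusters in a row} \label{subsec:clusters}

Let $d$ and $t$ be as in Lemma \ref{lem:separation}. Fix
\begin{equation*}
\sigma:=\frac{\gamma}{2d} \qquad\mbox{and an integer}\qquad K\geq\frac{14}{\gamma}.
\end{equation*}
Let $m$ be a large multiple of $d$, and put
\begin{equation*}
n:=Km, \qquad L:=(dK+2)m.
\end{equation*}
Fix a slope $s$ and a $b$-adic square $Q$ of any level $p$. The members of $Q[b^n]$ are $b$-adic of level $p+n$, and we measure the distance between two of them by
\begin{equation*}
\rho(P,P'):=\|g_P-g_{P'}\|_{C^d}.
\end{equation*}
Divide each of the $b^n$ rows into $b^t$ {\em segments} of $b^{n-t}$ consecutive squares. Lemma \ref{lem:separation} applies to any two distinct squares of one segment.

Let $2\leq i\leq dK$. A subcollection $\BB$ of $Q[b^n]$ contained in one segment is a {\em cluster of order $i$} if it has a member $P_0$ such that
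\begin{equation}
\rho(P,P_0)\leq b^{-im} \qquad\mbox{for all $P\in\BB$},
\label{eq:cluster-close}
\end{equation}
and if in addition
\begin{equation}
\#\{P'\in\BB: \rho(P,P')\leq b^{-(i+1)m}\}\leq b^{-\sigma m}\,\#\BB \qquad\mbox{for all $P\in\BB$}.
\label{eq:cluster-spread}
\end{equation}

\begin{lemma} \label{lem:decomposition}
For large $m$, the members of $Q[b^n]$ in any one row can be partitioned into clusters and a remainder of at most $Cn^2b^{6m+\gamma n/2}$ squares.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:slope} with $M=b^n$. In case (a), we put the whole row in the remainder. In case (b), each $P\in Q[b^n]$ satisfies $|g_P'|\leq Cn$ on $[0,1]$, because $g_P'(u)=G'\big((w(P)+u)/b^{p+n}\big)$. Since $P$ meets $\Gamma_s$ and $F_{p+n}$ is bounded, also $|g_P(0)|\leq Cn$. If $w(P)\equiv w(P')\pmod{b^j}$, then \eqref{eq:second-derivative} shows that
\begin{equation*}
\rho(P,P')\leq|g_P(0)-g_{P'}(0)|+|g_P'(0)-g_{P'}'(0)|+Cb^{-j}.
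\end{equation*}
Take the least $j$ with $Cb^{-j}\leq b^{-2m}/3$. Sort the squares by $w(P)$ modulo $b^j$, and by the values of $g_P(0)$ and $g_P'(0)$ to within $b^{-2m}/3$. This divides $Q[b^n]$ into at most $Cn^2b^{6m}$ classes of $\rho$-diameter at most $b^{-2m}$.

Now consider the members of $Q[b^n]$ in one segment. We remove clusters in stages $i=dK,dK-1,\dots,2$, so that the following holds at the start of stage $i$:
\begin{itemize}
\item[$(*_i)$] each remaining square has at most $b^{\sigma(dK-i)m}$ remaining squares, itself included, within distance $b^{-(i+1)m}$.
\end{itemize}
By Lemma \ref{lem:separation}(i), distinct squares of the segment are at distance at least $cb^{-dKm}$, so $(*_{dK})$ holds for large $m$. During stage $i$, as long as some remaining square $P_0$ has more than $b^{\sigma(dK-i+1)m}$ remaining squares within distance $b^{-im}$, we remove all of those squares. By $(*_i)$ they form a cluster of order $i$. When no such $P_0$ is left, $(*_{i-1})$ holds.

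At the end $(*_1)$ holds, so each of the above classes contains at most $b^{\sigma dKm}=b^{\gamma n/2}$ remaining squares of the segment. Summing over the classes and the $b^t$ segments completes the proof.
\end{proof}

Lemma \ref{lem:refine} gives $\|\BB[b^L]\|_q\leq\Lambda(b^L)\,\#\BB$ for any collection $\BB$ in one row. For a cluster we can gain an exponential factor.

\begin{lemma} \label{lem:gain}
There is $\eta\in(0,1/2]$ such that for each $\eps>0$, all large $m$ and every cluster $\BB$,
\begin{equation*}
\|\BB[b^L]\|_q\leq C_\eps\,b^{(\tau+\eps)L-\eta m}\,\#\BB.
\end{equation*}
\end{lemma}

\begin{proof}
Let $\BB$ have order $i$, and let $P_0$ be as in \eqref{eq:cluster-close}. Put
\begin{equation*}
\ell:=im, \qquad r:=m/d, \qquad M:=b^{2m},
\end{equation*}
so that $r\leq 2m\leq\ell\leq L-2m$. Call an ordered pair $(P,P')\in\BB^2$ {\em far} if $\rho(P,P')>b^{-\ell-m}$. For a far pair, Lemma \ref{lem:separation}(ii) with $\delta=b^{-r}$ shows that the set
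\begin{equation*}
Z(P,P'):=\{u\in[0,1): |g_P(u)-g_{P'}(u)|\leq b^{-\ell-2m}\}
\end{equation*}
meets at most $C$ of the $b$-adic intervals of length $b^{-r}$. Call such an interval {\em bad} if it meets $Z(P,P')$ for more than $b^{-\sigma m}(\#\BB)^2$ far pairs, and {\em good} otherwise. There are at most $Cb^{\sigma m}$ bad intervals.

Each member of $\BB[b^r]$ lies in some $P\in\BB$, and in the coordinates of $P$ its base is one of these intervals. Split $\BB[b^r]$ accordingly into $\BB_{\rm bad}$ and $\BB_{\rm good}$. The first collection occupies at most $b^r$ rows, with at most $Cb^{\sigma m}\#\BB$ squares in each. Since $\gamma r=2\sigma m$,
\begin{equation}
\|\BB_{\rm bad}\|_q\leq Cb^{r/q+\sigma m}\,\#\BB=Cb^{\tau r-\sigma m}\,\#\BB.
\label{eq:bad}
\end{equation}

We next estimate $\GG:=\BB_{\rm good}[b^{\ell-r}M]$. Call $j\in\{0,\dots,b^\ell-1\}$ good if $I_j:=[jb^{-\ell},(j+1)b^{-\ell})$ lies in a good interval. For $P\in\BB$, put
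\begin{equation*}
z_j(P):=\big\lfloor b^\ell M\,(g_P-g_{P_0})(jb^{-\ell})\big\rfloor.
\end{equation*}
By \eqref{eq:cluster-close}, $z_j(P)\in[-M,M]$. Let $\nu_j$ be the distribution of $z_j(P)$ when $P$ is chosen uniformly from $\BB$. If $z_j(P)=z_j(P')$, then either $(P,P')$ is not far, or $jb^{-\ell}\in Z(P,P')$. For good $j$, \eqref{eq:cluster-spread} therefore gives $\sum_z\nu_j(z)^2\leq 2b^{-\sigma m}$. Thus $\max\nu_j\leq M^{-\sigma/5}$ when $m$ is large. Take $\eta_0$ from Lemma \ref{lem:smoothing} with $\beta=\sigma/5$. Then
\begin{equation}
\|\nu_j*N_{R,M}\|_q\leq M^{\tau-\eta_0} \qquad\mbox{for all good $j$ and all squares $R$}.
\label{eq:smoothed}
\end{equation}

Let $\PP$ consist of $P_0$ and the two congruent squares directly above and below it. In the coordinates of $P_0$, each $R\in\PP[b^\ell]$ has the form $I_j\times[\kappa b^{-\ell},(\kappa+1)b^{-\ell})$; write $j=j(R)$ and $\kappa=\kappa(R)$. Number the rows of $\GG$ starting from $0$ at the lower edge of $P_0$, and let $V(k)$ be the number of members of $\GG$ in row $k$. We claim that
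\begin{equation}
V(k)\leq\#\BB\sum_{\omega=-2}^{1}\ \sum_{\substack{R\in\PP[b^\ell]\\ j(R)\ {\rm good}}}\big(\nu_{j(R)}*N_{R,M}\big)\big(k+\omega-\kappa(R)M\big).
\label{eq:convolution}
\end{equation}

Indeed, take a member of $\GG$ in row $k$. It lies in some $P\in\BB$, and in the coordinates of $P$ its base is a subinterval $U$ of $I_j$ for some good $j$. There is $u\in U$ with
\begin{equation*}
b^\ell M\,(g_P+F_{p+n})(u)\in[k,k+1).
\end{equation*}
By \eqref{eq:cluster-close}, $g_P-g_{P_0}$ varies over $I_j$ by at most $b^{-2\ell}\leq(b^\ell M)^{-1}$. With $z=z_j(P)$, this gives $b^\ell M(g_P-g_{P_0})(u)\in[z-1,z+2)$, and so
\begin{equation*}
b^\ell M\,(g_{P_0}+F_{p+n})(u)\in(k-z-2,k-z+2).
\end{equation*}
In the coordinates of $P_0$, the graph therefore meets the square with the same base $U$ in row $k-z+\omega$, for some $\omega\in\{-2,-1,0,1\}$. That square belongs to $R[M]$ for some $R\in\PP[b^\ell]$ with $j(R)=j$. Hence, for given $P$ and $j$, the number of possible $U$ is at most
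\begin{equation*}
\sum_{\omega=-2}^{1}\ \sum_{R:\,j(R)=j}N_{R,M}\big(k-z_j(P)+\omega-\kappa(R)M\big).
\end{equation*}
Summing over $P\in\BB$ and good $j$ proves \eqref{eq:convolution}.

Each convolution in \eqref{eq:convolution} is supported in $[-M,2M)$, so for given $k$ and $\omega$ at most three values of $\kappa$ contribute. By \eqref{eq:smoothed}, the terms with given $\omega$ and $\kappa$ have a sum whose $\ell^q$ norm is at most $M^{\tau-\eta_0}$ times the number of members of $\PP[b^\ell]$ in row $\kappa$. It follows that
\begin{equation}
\|\GG\|_q\leq 12M^{\tau-\eta_0}\,\|\PP[b^\ell]\|_q\,\#\BB\leq 36M^{\tau-\eta_0}\Lambda(b^\ell)\,\#\BB.
\label{eq:good}
\end{equation}

Finally, $\BB[b^L]=\BB_{\rm bad}[b^{L-r}]\cup\GG[b^{L-\ell-2m}]$. Combining Lemma \ref{lem:refine} with \eqref{eq:growth}, \eqref{eq:bad} and \eqref{eq:good}, we obtain
\begin{equation*}
\|\BB[b^L]\|_q\leq C_\eps\,b^{(\tau+\eps)L}\big(b^{-\sigma m}+b^{-2\eta_0m}\big)\#\BB.
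\end{equation*}
So we can take $\eta:=\min\{\sigma,2\eta_0,1/2\}$, which does not depend on $\eps$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:dichotomy}} \label{subsec:conclusion}

\begin{proof}[Proof of Proposition \ref{prop:rate}]
Keep the assumption \eqref{eq:assumption} and the notation of the last subsection, and put $\eps:=\eta/\big(2(K+dK+2)\big)$. Then $\eta m=2\eps(n+L)$. Let $\EE$ consist of the members of $Q[b^n]$ in one row, and partition $\EE$ as in Lemma \ref{lem:decomposition}. Applying Lemma \ref{lem:gain} to the clusters and Lemma \ref{lem:refine} to the remainder, we get
\begin{equation*}
\|\EE[b^L]\|_q\leq Cb^{(\tau+\eps)L}\big(b^{-\eta m}\,\#\EE+n^2b^{6m+\gamma n/2}\big).
\end{equation*}
Taking the $\ell^q$ norm over the $b^n$ rows gives
\begin{equation*}
\|Q[b^{n+L}]\|_q\leq Cb^{(\tau+\eps)L}\big(b^{-\eta m}\Lambda(b^n)+n^2b^{n/q+6m+\gamma n/2}\big).
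\end{equation*}
By the choice of $K$, the last exponent equals $\tau n+6m-\gamma n/2\leq\tau n-m$. Using \eqref{eq:growth} and $\eta\leq 1/2$, we conclude that
\begin{equation}
\|Q[b^{n+L}]\|_q\leq Cb^{(\tau+\eps)(n+L)-\eta m}=Cb^{(\tau-\eps)(n+L)}.
\label{eq:improved}
\end{equation}
This holds for all $s$, all $b$-adic squares $Q$ and all large multiples $m$ of $d$.

Now let $P$ be any square, of side $r$, and let $M$ be large. Choose the least multiple $m$ of $d$ for which $M':=b^{n+L}\geq M$. Then $M'\leq CM$. Cover $P$ by a collection $\QQ$ of at most four $b$-adic squares from one grid, with side in $[r,br)$. Every member of $P[M]$ contains a point of $\Gamma_s$, so it meets a member of $\QQ[M']$. The squares in these two collections have comparable sides, so each square or row of either grid meets boundedly many squares or rows of the other. By \eqref{eq:improved},
\begin{equation*}
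\|P[M]\|_q\leq C\|\QQ[M']\|_q\leq CM^{\tau-\eps}.
\end{equation*}
Thus $\Lambda(M)\leq CM^{\tau-\eps}$ for all large $M$, contrary to the definition of $\tau$. Hence \eqref{eq:assumption} is false.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $q>\max\{1,1/\eps\}$. By Proposition \ref{prop:rate}, $\Lambda(M)\leq CM^\eps$ for all $M$. We may assume that $I$ is closed on the left and open on the right. Put $M:=\lceil|I|/\delta\rceil$, so that $\delta/2\leq|I|/M\leq\delta$. The rectangle $I\times[y-\delta,y+\delta]$ is covered by five rectangles of height $|I|/M$, each of which is the bottom row of a square $Q$ with base $I$. In each of these rows, $\Gamma_s$ meets $N_{Q,M}(0)\leq\Lambda(M)$ squares. Their bases have length at most $\delta$ and cover the set in question.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dichotomy}]
Choose $a>0$ with $|\hat\phi(k)|\leq Ce^{-2a|k|}$. Each nonzero integer has a unique representation $kb^n$ with $b\nmid k$. Collecting terms by frequency shows that, up to an additive constant, $W_\phi$ has the form \eqref{eq:class} with
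\begin{equation*}
\hat\phi_n(k)=b^n\,\widehat{W_\phi}(kb^n)=\sum_{j=0}^n b^j\hat\phi(kb^j), \qquad b\nmid k.
\end{equation*}
These sums are bounded by $Ce^{-a|k|}\sum_{j\geq 0}b^je^{-ab^j}$, which gives the first condition in \eqref{eq:conditions}. As $n\to\infty$ they converge to limits $\beta_k$. If some $\beta_k$ is nonzero, the second condition holds as well, and Theorem \ref{thm:main} applies. If every $\beta_k$ is zero, then
\begin{equation*}
|\widehat{W_\phi}(kb^n)|\leq\sum_{j>n}b^j|\hat\phi(kb^j)|\leq Ce^{-a|k|b^n},
\end{equation*}
so $W_\phi$ is real analytic.
\end{proof}

\section{Images and restrictions} \label{sec:consequences}

\begin{proof}[Proof of Theorem \ref{thm:images}]
Let $\eps>0$. By Theorem \ref{thm:main} with $s=0$, for each interval $J$ with $0<|J|\leq 1$, the set $[0,1]\cap f^{-1}(J)$ is covered by at most $C|J|^{-\eps}$ intervals of length $|J|$. This proves (ii).

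For (i), periodicity and countable stability allow us to assume $E\subset[0,1]$. Given a cover of $f(E)$ by short intervals $J_i$, we obtain in this way a cover of $E$ by equally short intervals $I$ with
\begin{equation*}
\sum_I|I|^{\alpha+\eps}\leq C\sum_i|J_i|^\alpha \qquad\mbox{for all $\alpha>0$}.
\end{equation*}
Hence $\dim_H E\leq\dim_H f(E)+\eps$. In the other direction,
\begin{equation*}
|f(x)-f(x')|\leq C\sum_{n=0}^\infty\min\{|x-x'|,b^{-n}\},
\end{equation*}
so $f$ is H\"older continuous of every order less than one. This implies $\dim_H f(E)\leq\dim_H E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:restrictions}]
Fix $\eps>0$, take $C$ from Theorem \ref{thm:main}, and choose an integer $M\geq 2$ with $2C\leq M^\eps$. For $p\in\NN$, let $E_p$ be the set of $x\in E$ for which there is a real number $s$ such that
\begin{equation*}
|f(x')-f(x)-s(x'-x)|\leq|x'-x|/M \qquad\mbox{for all $x'\in E$ with $|x'-x|\leq M^{-p}$}.
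\end{equation*}
By hypothesis, $E=\bigcup_p E_p$. Let $I$ be a half-open $M$-adic interval of length at most $M^{-p}$ that meets $E_p$. On $E_p\cap I$, the function $f$ is within $|I|/M$ of an affine function. By Theorem \ref{thm:main}, $E_p$ meets at most $2CM^\eps\leq M^{2\eps}$ of the $M$-adic subintervals of $I$ of length $|I|/M$. Iterating gives $\dim_H E_p\leq 2\eps$ for every $p$. Thus $\dim_H E\leq 2\eps$, and $\eps$ was arbitrary.

The last statement of the theorem follows, since a convex function is differentiable outside a countable set.
\end{proof}

\section{Open problems} \label{sec:open}

The proof gives no explicit rate in Theorem \ref{thm:main}, and it uses both the integrality of $b$ and the lower bound in \eqref{eq:conditions}. This leaves the following questions.

\medskip
\noindent {\bf Problem 1.} Is there a constant $C$ such that, for small $\delta$, every level set of $W$ in $[0,1]$ can be covered by $(\log(1/\delta))^C$ intervals of length $\delta$?

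\medskip
\noindent {\bf Problem 2.} Do all level sets of $W$ and $S$ have dimension zero when $b>1$ is not an integer?

\medskip
\noindent {\bf Problem 3.} Let $f(x)=\sum c_nb^{-n}\cos(2\pi b^nx+\theta_n)$, where $(c_n)$ is bounded and not identically zero, but may tend to zero. Must every level set of $f$ have Hausdorff dimension zero?

\end{document}
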